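# An approximate max-flow/min-cut theorem for node-capacitated string graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Mendel and Moharrami proved that node-capacitated planar networks have a bounded flow/cut gap when all terminals lie on one face. We prove a universal bound for arbitrary demands in every string graph, that is, in every intersection graph of curves in the plane. This class contains all planar graphs and all disk graphs. We obtain the same conclusion for planar polymatroid networks. Both results follow from an embedding theorem for planar metrics of bounded turning, which need not be shortest-path metrics. It provides an $L_1$ embedding in which the cuts that split a ball have total measure at most a constant times its radius. The proof is self-contained, and so it also gives a new proof of the recent theorem that planar graph metrics embed into $L_1$ with constant distortion.

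## 1 Introduction

Cuts are the obvious obstructions to routing a multi-commodity flow, and one would like to know in which networks they are, up to a constant factor, the only ones. Okamura and Seymour [OS81] showed that they are exactly the obstructions in an edge-capacitated planar network whose terminals share a face. We study capacities on vertices, with terminals anywhere.

**Vertex-capacitated flows.** We use the conventions of [LMM15]. Let $G$ be a connected graph with capacities $\mathsf{cap}(v)\ge0$ and demands $\mathsf{dem}(u,v)\ge 0$ between distinct vertices. A unit of flow along a path uses one unit of capacity at each internal vertex and half a unit at each end. Let $\mathsf{mcf}^v_G$ be the largest multiple of the demands that can be routed simultaneously.

For $S\subseteq V(G)$, put $\rho_S(u,v)=|S\cap\{u,v\}|/2$ if $S$ meets $\{u,v\}$. Otherwise $\rho_S(u,v)$ is $1$ or $0$ according to whether $S$ separates $u$ from $v$. The sparsest vertex cut has value
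$$\Phi^v_G=\min_S\frac{\sum_{v\in S}\mathsf{cap}(v)}{\sum_{u,v}\mathsf{dem}(u,v)\rho_S(u,v)}\ \ge\ \mathsf{mcf}^v_G .$$

With $k$ terminals, the gap $\Phi^v_G/\mathsf{mcf}^v_G$ is always $O(\log k)$ [FHL08]. In planar graphs it is $O(1)$ if the terminals lie on one face [LMM15], and $O(\gamma)$ if they lie on $\gamma$ faces [KLR19].

With vertex capacities, dense graphs can also have a small gap. The natural dense counterparts of planar graphs are the *string graphs*. These are the intersection graphs of curves in the plane or, equivalently, of connected vertex sets in a planar graph. For them a constant gap is known for uniform demands, and it underlies their separator theorem (see [Lee17, DRSW26]). Our main result allows all demands.

**Theorem 1.1.** *There is a constant $C$ such that $\Phi^v_G\le C\cdot\mathsf{mcf}^v_G$ for every string graph $G$, all vertex capacities and all demands.*

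### 1.1 Polymatroid networks

In the model of Chekuri, Kannan, Raja and Viswanath [CKRV12], each vertex $v$ carries a monotone submodular function $\rho_v$ on sets of incident edges, with $\rho_v(\emptyset)=0$. It bounds the total flow on each such set. The capacity of an edge set $J$ is the minimum of $\sum_v\rho_v(J_v)$ over all assignments of the edges of $J$ to endpoints, where $J_v$ is the set assigned to $v$. The sparsity of $J$ is its capacity divided by the demand it separates. Write $\Phi_G$ for the least sparsity and $\mathsf{mcf}_G$ for the concurrent flow value. We remove the one-face hypothesis from the polymatroid theorem of [LMM15] as well.

**Theorem 1.2.** *There is a constant $C$ such that $\Phi_G\le C\cdot\mathsf{mcf}_G$ in every planar polymatroid network.*

### 1.2 Embeddings and flow/cut gaps

For edge capacities, the worst gap in a graph equals the worst $L_1$ distortion of its shortest-path metrics [LLR95, GNRS04]. A recent preprint of OpenAI [OAI26a] bounds this distortion by a constant for planar graphs, and a companion [OAI26b] treats bounded treewidth.

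Two obstacles lie between the planar embedding theorem and Theorem 1.1. First, an $L_1$ embedding controls each edge separately, whereas a vertex must be paid for whenever any of its edges is cut [FHL08, LMM15]. Second, the relevant metrics are not planar graph metrics. Unweighted string graphs are quasi-isometric to planar graphs [Dav25, CCTZ26], but duality produces vertex weights. Vertex-weighted string graphs do not embed into planar graphs with bounded distortion [DRSW26].

What survives is a connectivity property. A metric space has *$\lambda$-bounded turning* if any two points $x,y$ lie in a compact connected set of diameter at most $\lambda d(x,y)$. In the plane, this is enough.

**Theorem 1.3.** *A metric space of $\lambda$-bounded turning that is homeomorphic to a subset of the $2$-sphere embeds into $L_1$ with distortion $O(\lambda)$.*

### 1.3 The embedding theorem

Let $Y=(V,E)$ be a finite connected planar graph. A vertex set is *connected* if it induces a connected subgraph. We call a metric $d$ on $V$ *connected* if any two vertices $u,v$ at finite distance lie in a connected set of diameter $d(u,v)$. Balls $B(x,t)$ are closed.

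**Theorem 1.4.** *There is a constant $C$ such that for every planar $Y$ and every finite connected metric $d$, some measure $\mu$ on the subsets $J\subseteq E$ has the following properties.*

*(A) For all $x$ and $t$, the sets $J$ that contain an edge with both ends in $B(x,t)$ have measure at most $Ct$.*

*(B) For all $x,y$, the sets $J$ that separate $x$ from $y$ have measure at least $d(x,y)$.*

*Proof of Theorem 1.1.* By duality, $\mathsf{mcf}^v_G$ is the infimum of $\sum\mathsf{cap}(v)\ell(v)/\sum\mathsf{dem}(u,v)d_\ell(u,v)$ over positive vertex lengths $\ell$. Here $d_\ell$ counts the two ends of a path with weight $1/2$.

Represent $G$ by connected sets $K_v$ that cover a planar graph $Y$, and choose $x_v\in K_v$. For $x\ne y$, let $d(x,y)$ be the least total length of a chain of successively intersecting sets $K_v$ from $x$ to $y$. This is a connected metric, and $K_v\subseteq B(x_v,\ell(v))$. Also $d_\ell(u,v)\le d(x_u,x_v)+(\ell(u)+\ell(v))/2$.

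Send $J$ to the set $S$ of all $v$ such that $K_v$ spans an edge of $J$. If $J$ separates $x_u$ from $x_v$, then $\rho_S(u,v)\ge1/2$. Add mass $\ell(v)$ on each singleton $\{v\}$ to the image of $\mu$. The resulting measure gives mass at most $(C+1)\ell(v)$ to the sets containing $v$, and $\int\rho_S(u,v)\ge d_\ell(u,v)/2$. Averaging gives $\Phi^v_G\le2(C+1)\,\mathsf{mcf}^v_G$. ∎

*Proof of Theorem 1.2.* By the duality theorem of [CKRV12, §3], $\mathsf{mcf}_G$ is the infimum of
$$\frac{\sum_v\int_0^\infty\rho_v(\{e:\ell_v(e)\ge\theta\})\,d\theta}{\sum_{u,v}\mathsf{dem}(u,v)\,d(u,v)}$$
over positive numbers $\ell_v(e)$, where $d$ is the shortest-path metric with lengths $\ell_u(uv)+\ell_v(uv)$. Apply Theorem 1.4 to $d$, and assign each edge $e$ to an endpoint $v$ maximizing $\ell_v(e)$. The edges assigned to $v$ with $\ell_v(e)\in[2^j,2^{j+1})$ lie in $B(v,2^{j+2})$. By subadditivity,
$$\int\rho_v(J_v)\,d\mu\le\sum_jC2^{j+2}\rho_v(\{\ell_v\ge2^j\})\le8C\int_0^\infty\rho_v(\{\ell_v\ge\theta\})\,d\theta .$$
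Now average, using (B). ∎

*Proof of Theorem 1.3.* By the standard compactness argument, it suffices to embed each finite subset $X$. Choose a connecting set for every pair in $X$. Thicken these sets, and the points of $X$, to polygonal regions with the same intersection pattern. This represents them by connected sets in a planar graph. Weight each connecting set by its diameter. On $X$, the resulting chain metric lies between $d$ and $\lambda d$. Apply Theorem 1.4 and color the components of $Y-J$ by independent fair bits. ∎

We now outline the proof of Theorem 1.4.

**First step: random functions on an annulus.** Given two connected sets, we build a height function $h$ between them whose sublevel and superlevel sets are all connected. At each place and scale, either $h$ is almost constant, or a steep path passes nearby. We then tilt $h$ randomly at all scales. A $K_{3,3}$ argument shows that the tilted function separates any two points that are both near steep paths.

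**Second step: recycling.** Where $h$ is almost constant, the tilted function may separate nothing, but it still contributes to (A). There we replace its level sets by cuts from smaller annuli. The replacement has at most a quarter of the original weight.

**Third step: filling up to a cap.** Going from large scales to small ones, we add new cuts wherever the total weight is below a fixed cap. If the weight is near the cap at both points of a pair, then many annuli are steep at both points, and the first step applies. Pairs separated by a small bottleneck need a separate and simpler construction.

Several ingredients come from earlier work. Refining monotone cuts from coarse to fine scales goes back to Sidiropoulos [Sid13]. We take from [OAI26a] the local form $h\pm\kappa P$ of the tilt, and the alternative between raising $P$ and finding a path on which it is tight. Section 2 adapts the random decomposition and potential argument of Abraham et al. [AGGNT19]. Lexicographically minimal extensions are a standard tool (see [KRSS15]). Our rounding uses the first-center rule of [CKR04] at a varying scale, in the spirit of the retractions in [LN05, LMM15]. The $K_{3,3}$ argument is specific to the plane, and we do not settle the corresponding question for all minor-closed families.

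### 1.4 Preliminaries

From now on, metrics may take the value $\infty$. In a connected metric, balls and neighborhoods of connected sets are connected. For $D\subseteq V$ and $u\neq v$, let $d_D(u,v)$ be the least diameter of a connected subset of $D$ containing both. This is a connected metric with $d_D\ge d$. If $B(x,3t)\subseteq D$, then $d$ and $d_D$ have the same ball $B(x,t)$ and agree on it.

Write $\operatorname{osc}(f,K)=\max_Kf-\min_Kf$. The *slope* of $f$ on $K$ is $\operatorname{osc}(f,K)/\operatorname{diam}K$, or zero for a singleton. A set is *$w$-light* if it is connected and has diameter at most $w$. A *cut* is a function $V\to\{0,1\}$, identified with its support. It *splits* $K$ if it is not constant on $K$.

We attach a pendant vertex $o$ to $Y$, at infinite distance from all other vertices. For $Q\not\ni o$ and $a>0$, let $Z(Q,a)$ be the component of $o$ in $\{z:d(z,V\setminus Q)\le a\}$. A connected set can leave this component only through a vertex at distance more than $a$ from $V\setminus Q$. Hence
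$$z\notin Z(Q,a),\ \ d(z,Z(Q,a))\le t\quad\Longrightarrow\quad d(z,z')\le t\text{ for some }z'\text{ with }d(z',V\setminus Q)>a.\tag{1}$$

The letter $C$ denotes universal constants whose values may change. The named constants are chosen in the order $\alpha,\beta,\varepsilon,c_1,L,\eta,c,\delta,\Theta,n$. Up to the last paragraph of the paper, $C$ does not depend on $\Theta$ or $n$.

## 2 Ordered covers

We need to cover $V$ by small connected sets. We do not ask for bounded overlap, but only that few sets come near a point before one of them contains a ball around it.

**Lemma 2.1.** *There is a constant $\alpha$ with the following property. Let $d$ be a connected metric, let $\sigma:V\to(0,\infty)$ be $10^{-3}$-Lipschitz, and fix at most two disjoint connected sets, called poles. There is a random ordered list of centers $p$, with connected sets $p\in T_p\subseteq N_p\subseteq D_p$ that avoid the poles, such that:*

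*(i) The sets $T_p$ cover the complement of the poles. Also $N_p\subseteq B(p,9\sigma(p))$, and $N_p$ contains every $z$ with $d_{D_p}(z,T_p)\le\sigma(p)/2$.*

*(ii) Suppose $B_x=B(x,\sigma(x)/3)$ avoids the poles. Then $B_x\subseteq T_p$ for some $p$. Consider the centers $q$, up to and including the first such $p$, for which $N_q$ meets $B_x$. Each has $B_x\subseteq D_q$, and their number $\nu(x)$ satisfies $\mathbb E\,\nu(x)^2\le\alpha$.*

*(iii) Suppose there is a pole, $K$ is connected, $N_p$ meets $K$, and $q$ comes after $p$. If $d(q,K)>40\max_K\sigma$, then $K$ lies in a component of $V\setminus N_q$ that contains a pole.*

*Proof.* A *step* is a connected set $K$ with $\operatorname{diam}K\le\min_K\sigma$. For connected $D$, let $\Gamma_D$ be the path metric on $D$ in which a move inside a step contained in $D$ costs $1$, and a move along any edge costs $100$.

Remove the poles, and then remove *clusters* one at a time as follows. Take a component $D$ of what remains. Its *neighbors* are the adjacent poles and clusters. Choose a vertex of $D$ adjacent to a neighbor, and take a $\Gamma_D$-geodesic from it to a vertex adjacent to each neighbor. If there is no neighbor, take a single vertex. Append the vertices of these geodesics to the list as centers $p$. Put $D_p=D$, and let $T_p$ and $N_p$ be the $\Gamma_D$-balls about $p$ of radii $7$ and $8$. Draw $\xi\in\{1,\dots,6\}$ with $\mathbb P(\xi\ge i)=2^{1-i}$. The new cluster is the $\xi$-neighborhood of the new centers in $\Gamma_D$.

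Clusters are connected, and the clusters adjacent to a component are pairwise adjacent. As $Y$ has no $K_5$ minor, there are at most three of them. So each round uses at most five geodesics. Part (i) is immediate.

For (ii), note that $B_x$ is a step. It remains inside one component until a cluster first meets it, and then it lies in $T_p$ for a center of that cluster. Every center $q$ counted by $\nu(x)$ therefore has $B_x\subseteq D_q$ and $\Gamma_{D_q}(x,q)\le9$. There are at most $95$ such centers per round.

To count the rounds, let $D$ be the current component of $x$. For each adjacent cluster $X$, let $a(X)$ be the $\Gamma_D$-distance from $x$ to a vertex adjacent to $X$. Put $\Psi=\sum_X2^{-a(X)}$. Suppose the next centers in $D$ are at distance $b$ from $x$. If $\xi<b$, the new cluster has $a\le b-\xi$, and every old term with $a(X)<b-\xi$ is unchanged. If $\xi\ge b$, then $x$ is removed, and we give $\Psi$ the final value $2^{\xi-b}$. Since $\mathbb E2^\xi=7$, the expected increase of $\Psi$ is at least
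$$7\cdot2^{-b}-\sum_X2^{-a(X)}\,\mathbb P(\xi\ge b-a(X))\ \ge\ 2^{-b}.$$
We always have $0\le\Psi\le64$. So, given any history, the expected number of remaining rounds with $b\le9$ is at most $2^{15}$. The second moment of the number of such rounds is therefore at most $2^{31}$. This proves (ii).

For (iii), the distance assumption shows that $N_q$ avoids the connected set $K\cup N_p$. It suffices to join $p$ to a pole outside $N_q$. If $p$ belongs to an earlier round than $q$, use the clusters of earlier rounds, which avoid $D_q$. Otherwise follow the geodesic through $p$ to one of its ends, and continue through earlier clusters. If $N_q$ blocks both directions, there are centers on both sides of $p$ within $\Gamma_{D_q}$-distance $9$ of $q$. Then $\Gamma_{D_q}(p,q)\le18$, contrary to the distance assumption. ∎

We enlarge $\alpha$ so that $\alpha\geq100$ and the next statement holds.

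**Corollary 2.2.** *For every $\Delta>0$ there is a random partition into cells of diameter at most $\Delta$ such that each ball $B(x,\Delta/\alpha)$ lies in one cell with probability at least $1/2$.*

*Proof.* Use no poles and $\sigma=\Delta/18$. Draw $\zeta$ uniformly from $[0,\sigma/2]$, and assign $z$ to the first $p$ with $d_{D_p}(z,T_p)\le\zeta$. For $t\le\sigma/9$, only the $\nu(x)$ centers in (ii) can split $B(x,t)$. Each does so with probability at most $4t/\sigma$. ∎

## 3 Bottlenecks

This section separates a point from any small connected set that cuts it off from $o$.

**Proposition 3.1.** *There are a constant $\beta\ge1$ and a measure $\mu_0$ satisfying (A) with the following property. Let $0<b\le\operatorname{diam}(V\setminus\{o\})$. Suppose $N$ is $b$-light, meets every path from $z$ to $o$, and has $d(z,N)\ge\beta b$. Then the sets $J$ that separate $z$ from $N$ have $\mu_0$-measure at least $b$.*

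*Proof.* Take a decreasing geometric sequence $w_j$ of powers of two, with a large constant ratio, starting above the diameter. Put $\rho_j=100\alpha w_j$ and $H_j=100\rho_j$. After stage $j$ we hold a collection of functions. Each has slope at most $1$ on $w_j$-light sets, and its nonempty sublevel sets are connected and contain $o$. Its *support* is the union of the $w_j$-light sets on which it is not constant. We drop the index $j$ while describing a stage.

*Updating.* Take a uniformly shifted grid of spacing $H$, and let $\lceil\cdot\rceil$ round up to it. Let $\lambda(u,z)$ be the least total diameter of a chain of $w$-light sets from $u$ to $z$. Replace each function $f$ by
$$f'(z)=\min\Big(\lceil f(z)\rceil,\ \min\{f(u)+\lambda(u,z):\lceil f(u)\rceil<\lceil f(z)\rceil\}\Big).$$
Then $f\le f'\le\lceil f\rceil$. Let $u,v$ lie in a light set $K$. If $\lceil f(u)\rceil=\lceil f(v)\rceil$, then $|f'(u)-f'(v)|\le\operatorname{diam}K$ by the formula. If $\lceil f(u)\rceil<\lceil f(v)\rceil$, then $f'(u)\le f'(v)\le f(u)+\operatorname{diam}K$. So the slope bound persists.

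Suppose $f'(z)<\lceil f(z)\rceil=a+H$, and let $K_1,\dots,K_m$ be an optimal chain ending at $z$. Then
$$f'\le\max\Big(a,\ f'(z)-\sum_{k>i}\operatorname{diam}K_k\Big)\quad\text{on }K_i.\tag{2}$$
The chain starts in the connected set $\{f\le a\}=\{f'\le a\}$. It follows that the sublevel sets of $f'$ are connected and contain $o$. Such a point $z$ is also within $H+w$ of the old support. So the support moves by at most $2H$, and $f'=\lceil f\rceil$ at distance more than $2H$ from it.

*Adding functions.* Next take a partition from Corollary 2.2 with $\Delta=\rho$. For each cell $Q\not\ni o$ at distance at least $w$ from all supports, add the function $\min(40w,d(\cdot,Z(Q,50w)))$. By (1), its support is at distance more than $w$ from $V\setminus Q$. Thus after every stage $j$, different supports are at least $w_j/2$ apart.

Every function converges. For each $j$ and each $\theta\in[0,41w_j]$, let $J$ consist of the edges across which the limit of some function added at stage $j$ crosses $\theta$. Give $\theta$ Lebesgue measure, and sum over $j$.

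To check (A), let $w_{j+1}<20t\le w_j$. The functions added after stage $j$ account for measure $O(t)$. Of the others, at most one has its stage-$j$ support within $3H_{j+1}$ of $B(x,t)$. Its limit has oscillation $O(t)$ on the ball, and the remaining limits are constant there.

Now suppose $b\le w_j<2b$, and put $\beta=2000\alpha$, so that $d(z,N)\ge10\rho$. Before stage $j$, at most one function $f$ has support within $3H$ of $z$. With probability $1/2$, its value $f(z)$ lies in the middle half of a grid interval $(a,a+H]$. Assume this, if there is such an $f$.

If no updated support comes within $2\rho$ of $z$, then a function is added for the cell of $z$. It vanishes on $N$, because $N$ separates $B(z,\rho)$ from $o$. With probability at least $1/2$ it equals $40w$ at $z$.

Otherwise some $z'\in B(z,3\rho)$ has $f'(z')<a+H$. Choose $z'=z$ if possible, so that $f'(z)\ge f'(z')\ge a+H/5$. The set $N$ meets either the chain of $z'$ or $\{f\le a\}$. As $N$ is light, (2) gives $\max_Nf'\le f'(z)-40w$.

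In both cases later stages change values by less than $w$, so $z$ is separated from $N$ with expected measure $\Omega(w)$. Sum over the boundedly many sequences $w_j$ needed to include every power of two, and rescale. ∎

## 4 Random functions on an annulus

An *annulus* $\mathfrak a=(d,T,z_0,R)$ consists of a connected metric, a connected set $T$, a vertex $z_0$ and a scale $R>0$, with $d(z_0,T)>5R$. Its *exterior* is $\{d(\cdot,T)>5R\}$. Let $Z$ be the component of $z_0$ in the exterior. A function $V\to[0,R]$ is *tidy* if it equals $R$ on $T$ and $0$ on $Z$, and all its nonempty sublevel and superlevel sets are connected.

Put $\varepsilon=10^{-5}/\alpha$. Fix a sequence $r_j=r_0L^{-j}$, $j\in\mathbb Z$, where $L$ is a large power of two, and set
$$H_j=\frac{10^5r_j}{\varepsilon},\qquad A_j=\frac{10^3H_j}{\varepsilon},\qquad\tau_j=\frac{\varepsilon r_j}{100},\qquad w_j=\frac{\tau_j}{100},\qquad\kappa=\frac{\tau_j}{8A_j}.$$
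The number $\kappa\le\varepsilon$ does not depend on $j$. We take $L$ so large that $A_{j+1}\le w_j/100$, and impose further lower bounds on it below.

The construction has two phases. We write $\mathcal H$ for the randomness of the first.

**Proposition 4.1.** *There are constants $c_1,\eta\in(0,1)$ such that every annulus has a random tidy function $h$ and a random $1$-Lipschitz function $s:V\to(0,\varepsilon R]$, both determined by $\mathcal H$, and a random function $F:V\to[0,R]$, with the following properties.*

*(a) $F=R$ within distance $R/2$ of $T$. Also $F$ is constant on the $R/2$-neighborhood of each component of the exterior, and $F=0$ on $Z$.*

*(b) $\mathbb E[\operatorname{osc}(F,B(x,t))\mid\mathcal H]\le Ct$. If $t\le s(x)/2$, the bound improves to $16\varepsilon t$, and $\operatorname{osc}(h,B(x,t))\le2\varepsilon t$.*

*(c) If $2s(x)/\eta\le t\le R$, then $\operatorname{osc}(h,B(x,t))\ge\eta t$.*

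*(d) Let $r_j\le d(x,y)\le2r_j$ and $r_j\le\eta R$. There is an event $\mathcal G$, determined by $\mathcal H$, such that $\mathbb P(\mathcal G^c\cap\{s(x)\le u\})\le\frac14\mathbb P(s(x)\le u)$ for all $u\ge r_j$. If $\mathcal G$ holds and $s(x),s(y)\le w_j/2$, then $\mathbb E[\,|F(x)-F(y)|\mid\mathcal H]\ge2c_1r_j$.*

### 4.1 Straightening the height

A light set is *steep* if its slope is at least $\varepsilon$. Let $\Sigma(f,w)$ be the union of the $w$-light sets that are steep for $f$. A *column* for $g$ is a sequence of steep light sets $K_1,\dots,K_k$ with *links* $v_0,\dots,v_k$, where $v_{i-1}$ minimizes and $v_i$ maximizes $g$ on $K_i$.

Consider a grid of spacing $H$ in $\mathbb R$. Its *margins* are the closed intervals of radius $m$ about the grid points, where $w\le m\le H/100$. Its *gaps* are the open intervals between margins. For $t$ in a gap, let $\mathrm{lo}(t)<\mathrm{hi}(t)$ be the ends of that gap. For $t$ in a margin, put $\mathrm{lo}(t)=\mathrm{hi}(t)=t$.

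**Lemma 4.2.** *Let $f$ be tidy, with slope at most $1$ on $w$-light sets, and suppose $d(T\cup Z,\Sigma(f,w))>H/\varepsilon$. There is a tidy $g$ with slope at most $1$ on $w$-light sets such that:*

*(i) $\mathrm{lo}\circ f\le g\le\mathrm{hi}\circ f$.*

*(ii) $\operatorname{osc}(g,K)\le\operatorname{osc}(f,K)$ for every connected $K$ at distance more than $H/\varepsilon$ from $\Sigma(f,w)$.*

*(iii) Every $w$-light set that is steep for $g$ belongs to a column of total diameter at most $H/\varepsilon$, which includes a set that is steep for $f$. The end links satisfy $g(v_0)=\mathrm{hi}(f(v_0))$ and $g(v_k)=\mathrm{lo}(f(v_k))$. Either the column crosses one gap, overshooting it by at most $w$ at each end, or its values lie in one margin. In the second case, it contains a vertex whose $f$-value lies in that margin.*

*Proof.* Call a vertex *frozen* if its distance from $\Sigma(f,w)$ exceeds $H/\varepsilon$. Consider the functions $g:V\to[0,R]$ that satisfy (i) and equal $f$ at frozen vertices. Choose one that lexicographically minimizes the list of slopes on light sets, sorted in decreasing order. Since $f$ is a candidate, all these slopes are at most $1$.

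Let $K$ be steep. Some maximizer $v$ of $g$ on $K$ is frozen, or has $g(v)=\mathrm{lo}(f(v))$, or minimizes $g$ on a light set of at least the same slope. Otherwise, slightly lowering all the maximizers would improve the list. Use this to extend $K$ upwards until one of the first two alternatives occurs, and extend it downwards in the same way.

The internal links have $f$-values in gaps. They all use the same gap, because a light set cannot jump over a margin. So the column rises by at most $H$, and its total diameter is at most $H/\varepsilon$. Since $f(v_k)-f(v_0)\ge g(v_k)-g(v_0)$, one of its sets is steep for $f$. Therefore no vertex of the column is frozen, and its end values lie in margins. This gives the two cases in (iii). In the second case, if no link had its $f$-value in the margin, a light set would jump over that margin.

To make $g$ tidy, let $\hat g(z)$ be the maximum, over paths from $z$ to $T$, of the minimum of $g$ on the path. Then let $\check g(z)$ be the minimum, over paths from $z$ to $Z$, of the maximum of $\hat g$ on the path. Neither operation increases the oscillation on a connected set. The superlevel sets of $\hat g$ and the sublevel sets of $\check g$ are connected. For $0<t\le R$, the set $\{\check g\ge t\}$ is obtained from $\{\hat g\ge t\}$ by adding components of its complement, so it is connected too.

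Because $f$ is tidy, both operations preserve (i). They also preserve the values at the links: follow the column to its end, and continue in a superlevel or sublevel set of $f$. So $\check g$ has all the required properties. ∎

We now construct $h$. Let $\varphi$ be the piecewise linear function of $d(\cdot,T)$ that has values $R,\ R-\varepsilon R/2,\ \varepsilon R/2,\ 0$ at distances $R,2R,3R,4R$, and is constant outside this range. Let $j_0$ be the least index with $w_{j_0}\le\varepsilon R/100$. Let $h_{j_0}(z)$ be the minimum, over paths from $z$ to $Z$, of the maximum of $\varphi$ on the path.

As in the last proof, $h_{j_0}$ is tidy and oscillates no more than $\varphi$ on any connected set. If it is not constant on a connected set, its maximum there is at most that of $\varphi$. So its steep light sets lie within $w_{j_0}$ of $\{2R\le d(\cdot,T)\le3R\}$, and its values on them lie in $[\varepsilon R/3,R-\varepsilon R/3]$.

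At stage $j>j_0$, apply Lemma 4.2 twice with $H=H_j$.

1. Apply it to $h_{j-1}$ with $w=m=10r_j$ and the grid $H_j\mathbb Z$. Call the result $f_j$.
2. Apply it to $f_j$ with $w=w_j$ and $m=30r_j$, shifting the grid by an independent uniform number in $[H_j/4,3H_j/4]$. Call the result $h_j$.

Put $\Sigma_j=\Sigma(h_j,w_j)$. Then $\Sigma_j$ lies within $2H_j/\varepsilon$ of $\Sigma_{j-1}$, and stage $j$ does not increase the oscillation on any connected set farther than this from $\Sigma_{j-1}$. Eventually $\Sigma_j$ is empty and the functions stop changing. Let $h$ be the final function, so that $|h-h_j|\le3H_{j+1}$. Define
$$s(x)=\max_{j\ge j_0}\ \min\big(w_j,\ d(x,\Sigma_j)-10A_{j+1}\big).$$

Suppose $j$ attains this maximum and $t\le s(x)/2$. Then $B(x,t)$ is $w_j$-light and lies at distance more than $10A_{j+1}$ from $\Sigma_j$. It is not steep for $h_j$, and later stages do not increase the oscillation on it. This proves the claim about $h$ in (b).

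*Proof of (c).* We first show that
$$\operatorname{osc}(h_j,B(z,2H_j/\varepsilon))\ge40r_j\qquad(z\in\Sigma_j,\ j>j_0).\tag{3}$$
This is clear if the column of $z$ crosses a gap. Otherwise the column has total diameter at most $60r_j/\varepsilon$, so its $f_j$-values are within $90r_j/\varepsilon$ of a point of the second grid. It contains a set that is steep for $f_j$, and the values on this set are far from the first grid. The $f_j$-column of that set therefore crosses a gap of the first grid, and with it the whole margin in question. Consecutive links differ by at most $10r_j$, so two links have values in that margin differing by at least $40r_j$. The second application leaves those values unchanged. This proves (3).

Now take the least $j>j_0$ with $6H_j/\varepsilon\le t$. There is a constant $\eta$, depending on $L$, such that $w_j\ge\eta t$ whenever $t\le R$. We choose it so that also $w_{j_0+1}\ge\eta R$. If $s(x)\le\eta t/2$, then $d(x,\Sigma_j)\le w_j$, and (3) gives (c). ∎

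### 4.2 Tilting the height

Fix $\mathcal H$. For $d(u,v)\le w_j$, put $\ell_j(u,v)=d(u,v)$ if both vertices are within $w_j$ of $\Sigma_j$, and $\ell_j(u,v)=2d(u,v)$ otherwise. Where $\ell_j$ is defined, it is at least $\ell_{j-1}$.

We construct functions $F_j$, starting with $F_{j_0}=h$. The randomness consists of fair signs and of independent auxiliary choices. The auxiliary choices determine a partition of $V$ into *charts*, with a *field* $P$ on each chart. Given these choices, we maintain on each chart that
$$F_j=W\cdot(h+\omega\kappa P)+\text{constant},\qquad|P(u)-P(v)|\le\ell_j(u,v)\ \text{ if }d(u,v)\le w_j.\tag{4}$$
Here $W\ge0$ has mean $1$, and $\omega$ is a fair sign independent of $W$. Initially there is one chart, with $W=1$ and $P=0$.

We describe stage $j$ inside a chart $U$, dropping the index $j$ from the scales. First replace $(P,\omega)$ by $(-P,-\omega)$ with probability $1/2$. Call $z$ *movable* if $B(z,A)\subseteq U$ and $d(z,\Sigma_j)\le5A$.

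Put $\gamma=r/(2\alpha)$, and take a partition from Corollary 2.2 with $\Delta=r/2$. On each cell, let $\psi$ be an independent fair bit times the distance to the complement of the cell, truncated at $\gamma$. Then $\psi$ is $1$-Lipschitz. If $d(x,y)\ge r$, then $\psi(x)=\gamma$ and $\psi(y)=0$ with probability at least $1/8$.

Using two independent uniformly shifted grids, divide $U$ into *boxes*
$$X=\{z\in U:\ a\le P(z)<a+A,\ \ b\le h(z)<b+\tau\}.$$
The *band* of $X$ is $\{z\in U:b\le h(z)<b+\tau\}$. An *anchor* is a vertex of the band that is outside $X$ or is not movable. For $z$ in the band, define
$$\bar P(z)=\min\Big(P(z_k)+\sum_{i}\ell_j(z_{i-1},z_i)\Big).$$
The minimum is over sequences $z=z_0,\dots,z_k$ in the band, with jumps of length at most $w$, that end at an anchor. It is $\infty$ if there is no such sequence. Draw $\zeta\in[a,a+A-\gamma]$ and $\zeta'\in[0,A]$ uniformly, and put
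$$P^\sharp=\max\big(P,\min(\bar P,\psi+\zeta)\big),\qquad\Lambda=a-\zeta'+\frac{\min(h-b,\ b+\tau-h)}{\kappa}.$$
The function $P^\sharp$ satisfies the inequality in (4) on the band, and it equals $P$ at anchors. On $X$ we have $P\le P^\sharp\le a+A$. On $X$, set
$$\tilde P=\operatorname{median}(P,\Lambda,P^\sharp),\qquad F_j=F_{j-1}+W\omega\kappa(\tilde P-P).$$
Since $\tau=8\kappa A$, we have $\tilde P=P^\sharp$ wherever $h$ is in the middle half of $[b,b+\tau]$.

Split $X$ into four new charts. Where $\Lambda\le P$, keep the field $P$. Where $\Lambda>P$ and $\Lambda\ge P^\sharp$, use the field $P^\sharp$. Divide the rest between the lower and upper halves of the band. On these two parts, $F_j=W(1\pm\omega)h+\text{constant}$. So we give them the weights $W(1\pm\omega)$, the field $0$ and fresh signs. This restores (4) exactly, which is why no loss accumulates over the stages.

Let $F$ be the final function. The increments have mean zero, so $\mathbb EF=h$. Also $|F-h|\le A_{j_0+1}$, and $F=h$ at distance more than $6A_{j_0+1}$ from $\Sigma_{j_0}$. Hence $F$ takes values in $[0,R]$, and (a) holds.

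*Proof of (b).* For $u,v\in U$ with $d(u,v)\le w$, the nonnegative function $D=\kappa(\tilde P-P)$ satisfies
$$|D(u)-D(v)|\le|h(u)-h(v)|+4\kappa\,d(u,v).\tag{5}$$
Within a box, this follows from $D=\kappa\min(P^\sharp-P,(\Lambda-P)_+)$. For different boxes of one band, each vertex is an anchor for the other, so both values are at most $4\kappa d(u,v)$. For different bands, use that $D$ is at most the distance from $h$ to the ends of its interval.

Let $B=B(x,t)$ with $2t\le w_j$. Once $B$ has been divided among several charts, none of its vertices is movable again up to stage $j$. Let $W$ be the weight of the last chart, up to stage $j$, that contains $B$. By (4) and (5),
$$\operatorname{osc}(F_j,B)\le W\cdot\big(2\operatorname{osc}(h,B)+12\kappa t\big).\tag{6}$$
A later stage $i$ changes values on $B$ by at most $2^{i-j}W\kappa A_i$. Choosing $w_{j+1}<2t\le w_j$ gives the bound $Ct$. For $2t>w_{j_0}$ the bound is trivial.

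If $t\le s(x)/2$, choose instead the index $j$ that attains $s(x)$. No later stage moves a vertex of $B$, and (6) gives $16\varepsilon t$. ∎

### 4.3 Separating two points near columns

We prove (d). Note that $j>j_0$, and again drop $j$ from the scales. Let $\mathcal G$ be the event that $f_j(x)$ is at distance at least $H/100$ from the second grid of stage $j$. It fails with probability at most $1/4$, given the earlier stages. Those stages determine whether $s(x)\le u$ when $u\ge r$. This gives the first assertion.

Assume $\mathcal G$ and $s(x),s(y)\le w/2$. Then $x$ and $y$ are within $w$ of $\Sigma_j$.

**Lemma 4.3.** *Let $P$ be $1$-Lipschitz on $B(x,5A)$. Suppose that for each sign $\pm$ there is a sequence starting at $x$, with jumps of length at most $w$ and total length in $[A/5,A/4]$, such that every vertex $z$ of the sequence satisfies*
$$|h(z)-h(x)|\le\tau,\qquad\pm(P(z)-P(x))>(\ell_j\text{-length of the sequence up to }z)-\gamma .$$
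*Then $|P(x)-P(y)|\ge r/2$.*

*Proof.* Let $I=(I_-,I_+)$ be the gap of the second grid that contains $f_j(x)$. The sets
$$\mathsf{Top}=\{f_j\ge I_+\},\qquad\mathsf{Bot}=\{f_j\le I_-\}$$
are disjoint and connected. Since $f_j$ has slope at most $1$ on $10r$-light sets, $B(x,2r)$ avoids both.

A steep set within $w$ of $x$ has its $h_j$-values in $[I_-,I_+]$, so its column crosses $I$ from $\mathsf{Bot}$ to $\mathsf{Top}$. Along this column, $f_j$ changes by at least $H/200$ in each direction. The column is steep for $h_j$, so $h_j(x)$ is at distance at least $\varepsilon H/300\ge r$ from both ends of $I$.

Join consecutive vertices of the two sequences by $w$-light sets, obtaining connected sets $\pi^+$ and $\pi^-$. Their $h_j$-values lie in $I$, so they avoid $\mathsf{Top}\cup\mathsf{Bot}$.

Since $P$ is $1$-Lipschitz, the jumps with doubled $\ell_j$-length have total length less than $\gamma$ in each sequence. So the sequences contain vertices $z^\pm$ within $w$ of $\Sigma_j$ with $\pm(P(z^\pm)-P(x))\ge A/10$.

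For $z\in\{z^+,z^-,y\}$, join $z$ by a light set to a steep set, and take the column of that set. It crosses $I$. Delete $\mathsf{Top}\cup\mathsf{Bot}$ from the union of these sets, and let $C_z$ be the component of $z$. It has diameter at most $A/500$, and it is adjacent to both $\mathsf{Top}$ and $\mathsf{Bot}$. The values of $P$ show that the three sets $C_z$ are disjoint, and that $C_{z^\pm}$ avoids $\pi^\mp\cup B(x,2r)$.

Suppose $\pi^+\cup\pi^-$ avoids $C_y$. Delete the three sets $C_z$ from $\pi^+\cup\pi^-\cup B(x,2r)$, and take the component of $x$. It is adjacent to $C_{z^\pm}$ through $\pi^\pm$, and to $C_y$ through the ball. Together with $\mathsf{Top}$, $\mathsf{Bot}$ and the sets $C_z$, it forms a $K_{3,3}$ minor. This contradicts planarity.

So $\pi^+\cup\pi^-$ meets $C_y$, at a vertex whose $h_j$-value is within $2\tau$ of $h_j(y)$. The column is steep, so some vertex $z$ of the sequences has $d(z,y)\le4\tau/\varepsilon\le r/10$. Then $|P(z)-P(x)|\ge d(x,z)-\gamma\ge4r/5$, and the conclusion follows. ∎

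If $|h(x)-h(y)|\ge\kappa\gamma$, then (d) follows from $\mathbb EF=h$. Assume otherwise.

At a stage $i<j$, the ball $B(x,5A)$ can be divided among charts only by the two grids, by the middle of a band, or by the comparisons with $\Lambda$. These have uniform random offsets, so this happens with probability $O(A_j/\tau_i)$. For large $L$, with probability at least $1/2$ the ball lies in one chart when stage $j$ begins. Condition on this. The field $P$ is $1$-Lipschitz on the ball, since the ball is within $w_{j-1}$ of $\Sigma_{j-1}$.

Call a box *centered* if $h(x)$ and $h(y)$ lie in the middle half of its $h$-interval, and $P(x)$ lies in the middle half of its $P$-interval. The box of $x$ is centered with probability at least $1/8$. In that case it contains $y$, and averaging over the signs gives
$$\mathbb E|F_j(x)-F_j(y)|\ge\kappa\,|P^\sharp(x)-P^\sharp(y)| .$$
We show that the right side is at least $\kappa\gamma/4$ with probability bounded below independently of $L$.

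If $|P(x)-P(y)|\ge\gamma/4$, it suffices that $\zeta\le a+A/8$, since then $P^\sharp=P$ at both points.

Suppose $|P(x)-P(y)|<\gamma/4$. We claim that, for at least one outcome of the initial flip of $P$, every centered box has $\bar P(x)\ge P(x)+\gamma$. Otherwise, for each outcome, some sequence from $x$ to an anchor violates this inequality. By (4), so does each of its initial segments. Anchors are at distance at least $A/4$ from $x$, because all of $B(x,2A)$ is movable. Truncating the two sequences therefore contradicts Lemma 4.3.

For that outcome, suppose $\psi(x)=\gamma$, $\psi(y)=0$ and $P(x)-\gamma/2\le\zeta\le P(x)-\gamma/4$. This has probability at least $\gamma/(32A)$. Then $P^\sharp(x)\ge P(x)+\gamma/2$ and $P^\sharp(y)=P(y)$, as required.

Thus $\mathbb E|F_j(x)-F_j(y)|\ge3c_1r$ for a constant $c_1$ independent of $L$. Later stages change this expectation by $O(A_{j+1})$, which is at most $c_1r$ for large $L$. This completes the proof of Proposition 4.1. ∎

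## 5 Recycling

### 5.1 Rounding a cut

By induction on $R$, we associate with each annulus a random cut $S_{\mathfrak a}$ such that
$$S_{\mathfrak a}=1\text{ on }T,\qquad S_{\mathfrak a}=0\text{ on }Z,\qquad S_{\mathfrak a}\text{ is constant on each component of the exterior.}\tag{7}$$
Fix $t_0>0$ smaller than the least positive distance and all the radii $\rho_j$ used in Section 6. For $R<t_0$, let $S_{\mathfrak a}=V\setminus Z$. All radii $t$ below are at least $t_0$, so these cuts never enter the estimates.

The induction uses the following operation. Its data are a metric $d$, one or two poles, a function $\sigma$ as in Lemma 2.1, and a random cut $\chi$. We require that $\chi$ be constant on $B(x,60\sigma(x))$ whenever $B(x,\sigma(x)/3)$ meets a pole.

Sample an ordered cover independently of $\chi$. An *input* $i$ is a pair consisting of a center $p$ and a pole. Its annulus is $\mathfrak a_i=(d_{D_p},T_p,z_0,R_i)$, where $R_i=\sigma(p)/10$ and $z_0$ is in that pole. Sample the cuts $S_i=S_{\mathfrak a_i}$ independently. By (7), $S_i$ equals $1$ on $T_p$, is constant on each component of $V\setminus N_p$, and vanishes on the component containing its pole.

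The *winner* at $z$ is the first center all of whose inputs equal $1$ at $z$. A vertex of a pole is its own winner. The *rounding* of $\chi$ is the cut
$$S(z)=\chi(\text{winner at }z).$$
A winning center $p$ satisfies:
$$z\in N_p,\quad\text{or the component of }z\text{ in }V\setminus N_p\text{ contains no pole.}\tag{8}$$

**Lemma 5.1.** *If $K$ is connected and $\chi$ is constant within distance $40\max_K\sigma$ of $K$, then $S$ is constant on $K$.*

*Proof.* If $K$ meets a pole, then by (8) every winning center $q$ on $K$ has $N_q\cap K\ne\emptyset$. Otherwise let $p$ be the earliest winner on $K$. If $N_p$ avoids $K$, then $p$ wins throughout $K$. If $N_p$ meets $K$, then (8) and Lemma 2.1(iii) put every winner within $40\max_K\sigma$ of $K$. ∎

Put $c=\eta/1000$. For an annulus $\mathfrak a$ with $R\ge t_0$, take $h,s,F$ from Proposition 4.1. Define $S_{\mathfrak a}$ to be the rounding with poles $T,Z$ and
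$$\sigma=c\,s,\qquad\chi=\mathbf 1\{F>\theta\},\qquad\theta\text{ uniform in }(0,R).$$
Proposition 4.1(a) gives the requirement on $\chi$ and, with Lemma 5.1, property (7).

Rounding preserves the separation found in Section 4.3.

**Lemma 5.2.** *There is a constant $\delta>0$ such that, in Proposition 4.1(d), if $\mathcal G$ holds and $s(x),s(y)\le\delta r_j$, then $R\cdot\mathbb P(S_{\mathfrak a}(x)\ne S_{\mathfrak a}(y)\mid\mathcal H)\ge c_1r_j$.*

*Proof.* Let $p$ be a center that wins at $x$, and put $t=d(x,N_p)$. Suppose $t\ge4s(x)/\eta$. By (8), $B(x,t/2)$ lies in a component of $V\setminus N_p$ with no pole. Since $h$ is tidy, its values on that component lie between its extremes on $N_p$. By Proposition 4.1(b) and (c),
$$\eta\min(t/2,R)\le\operatorname{osc}(h,N_p)\le c\,s(p)\le c\min(4t,R),$$
which is impossible. So the winner is within $5s(x)/\eta$ of $x$, and similarly for $y$.

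Given $\mathcal H$, the winners are independent of $F$ and $\theta$. By Proposition 4.1(b), replacing $x,y$ by their winners changes $\mathbb E|F(x)-F(y)|$ by at most $C\delta r_j$. Choose $\delta$ small. ∎

### 5.2 Weights

Consider a rounding and a ball $B=B(x,t)$ with $\sigma(x)>100t$. Fix the cover. If $B(x,\sigma(x)/3)$ meets a pole, then $S$ is constant on $B$, and the sums below are empty.

Otherwise, call an input *visible* if its center $p$ has $N_p\cap B\ne\emptyset$ and precedes every center $q$ with $B\subseteq T_q$. By Lemma 2.1(ii) there are at most $2\nu(x)$ visible inputs. For each of them $R_i\ge\sigma(x)/11$, and the metric of $\mathfrak a_i$ has the same ball $B$ and agrees with $d$ on it. On $B$, the winner changes only through the visible inputs.

A visible input $i$ is *relevant* if we can give every other input a value that it takes somewhere on $B$, in such a way that the resulting value $\chi(\text{winner})$ depends on input $i$. Let $\iota_i(B)$ be the probability of this event. The event is independent of $S_i$, and it grows with $B$. By Lemma 2.1(iii), the two competing winners lie in $B(x,50\sigma(x))$. So relevance implies that $\chi$ splits this ball, and
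$$\iota_i(B)\le\pi:=\mathbb P\big(\chi\text{ splits }B(x,50\sigma(x))\big).\tag{9}$$

If $S$ splits $B$, then changing inputs one at a time shows that some relevant input splits $B$. Conversely, if $i$ is relevant and no other visible input splits $B$, then $S$ equals $S_i$ or $1-S_i$ on $B$. Summing over visible inputs, we obtain for $y\in B$
$$\mathbb P(S\text{ splits }B)\le\sum_i\iota_i(B)\,\mathbb P(S_i\text{ splits }B),\tag{10}$$
$$\mathbb P(S(x)\ne S(y))\ge\sum_i\iota_i(B)\,\mathbb P(S_i(x)\ne S_i(y))-\pi\Big(\sum_i\mathbb P(S_i\text{ splits }B)\Big)^2.\tag{11}$$

Fix $\Theta\ge100$. We define the *weight* $m$ and the *error* $e$ of an annulus at $B=B(x,t)$ recursively. The expectations are over $\mathcal H$ and the cover.
$$m(\mathfrak a;x,t)=\mathbb E\Big[\mathbf 1_{\sigma(x)\le\Theta t}+\mathbf 1_{\sigma(x)>\Theta t}\sum_i\frac R{R_i}\,\iota_i(B)\,m(\mathfrak a_i;x,t)\Big],$$
$$e(\mathfrak a;x,t)=\mathbb E\Big[\mathbf 1_{\sigma(x)>\Theta t}\Big(\frac t{\sigma(x)}+\sum_i\frac R{R_i}\,\iota_i(B)\,e(\mathfrak a_i;x,t)\Big)\Big].$$
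We say that the recursion *stops* when $\sigma(x)\le\Theta t$.

Since $50\sigma(x)\le s(x)/2$, Proposition 4.1(b) gives $\pi\le800\varepsilon\sigma(x)/R$. Hence, when the recursion does not stop,
$$\mathbb E\Big[\sum_i\frac R{R_i}\,\iota_i(B)\ \Big|\ \mathcal H\Big]\le2\alpha\cdot11\cdot800\,\varepsilon\le\frac14 .\tag{12}$$
By induction, $m\le1$. A second induction, using that relevance grows with the ball, gives
$$m(\mathfrak a;x',t')\le m(\mathfrak a;x,t)\qquad\text{if }d(x,x')+t'\le t.\tag{13}$$

The weight bounds the cost of a cut from above. It also bounds separation from below, provided that little weight is lost on passing to small balls about both points.

**Lemma 5.3.** *For every annulus,*
$$R\cdot\mathbb P(S_{\mathfrak a}\text{ splits }B(x,t))\le C\Theta t\cdot m(\mathfrak a;x,t).\tag{14}$$
*Suppose further that $\Theta\ge11/\eta$ and $r_j\le d(x,y)\le2r_j$. Put $t=3r_j$ and $t'=c\delta r_j/\Theta$. If $R\ge\Theta t/11$, then*
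$$R\cdot\mathbb P(S_{\mathfrak a}(x)\ne S_{\mathfrak a}(y))\ge c_1r_j\Big(m(\mathfrak a;x,t')+m(\mathfrak a;y,t')-\tfrac32m(\mathfrak a;x,t)\Big)-Cr_j\,e(\mathfrak a;x,t).\tag{15}$$

*Proof.* We use induction on $R$, and treat separately the events on which the recursion for $(x,t)$ does and does not stop.

If it stops, Lemma 5.1 shows that $S_{\mathfrak a}$ can split $B(x,t)$ only if $\chi$ splits $B(x,42\Theta t)$. This has conditional probability at most $C\Theta t/R$. If it does not stop, apply (10). This proves (14). Taking $\Theta=100$ and using $m\le1$, we obtain a bound that does not involve $\Theta$:
$$\mathbb P(S_{\mathfrak a}\text{ splits }B(x,t))\le Ct/R.\tag{16}$$

For (15), suppose first that the recursion for $(x,t)$ does not stop. Then neither do those for $(x,t')$ and $(y,t')$, and their coefficients $\iota_i$ are no larger. Apply (11) and the inductive hypothesis. By (16), $R$ times the last term of (11) is at most $C\nu(x)^2t^2/\sigma(x)$. Its expectation is covered by the first term in the definition of $e$.

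Now suppose the recursion stops, and condition on $\mathcal H$. If both smaller recursions stop as well, the contribution to the bracket in (15) is $1/2$, and $s(x),s(y)\le\delta r_j$. Otherwise, by (12), the contribution is at most $1+\frac14-\frac32=-\frac14$. In every case it is at most
$$\mathbf 1\{\mathcal G\text{ holds and }s(x),s(y)\le\delta r_j\}+\mathbf 1_{\mathcal G^c}-\tfrac14 .$$
We have $r_j\le\eta R$. By Proposition 4.1(d), the last two terms have nonpositive expectation on the stopping event. Lemma 5.2 accounts for the first term. ∎

## 6 Proof of the embedding theorem

Decrease $\delta$ so that $\delta\le1/\beta$. For each $j$, put
$$\rho_j=\frac{c\delta r_j}{2\Theta},\qquad b_j=\frac{\rho_j}{4\alpha},\qquad\sigma_j=\frac{b_j}{100\beta}.$$
Once $\Theta$ is fixed, we choose $n$ so large that $\sigma_j>3\Theta r_{j+n}$. Fix a residue class modulo $n$. We process its indices $j$ from large scales to small, restricting to the finitely many for which $[r_j,2r_j]$ contains a distance. Sums over indices refer to these.

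**The cuts.** At index $j$, take a partition from Corollary 2.2 with $\Delta=\rho_j$. Some cells $Q\not\ni o$ will be declared *active*. For each active cell, put $Z_Q=Z(Q,2b_j)$. Let $S_Q$ be the rounding of
$$\chi=\mathbf 1\{d(\cdot,Z_Q)>b_j\}$$
with the single pole $Z_Q$ and the constant function $\sigma=\sigma_j$. Let $J_j$ be the set of edges split by at least one $S_Q$. Define
$$\mu_1=\sum_j\rho_j\cdot\operatorname{law}(J_j).$$

For $\sigma_j>\Theta t$, define $m_j(x,t)$ to be the expectation of
$$\sum_{Q\text{ active}}\ \sum_i\frac{\rho_j}{R_i}\,\iota_i(B(x,t))\,m(\mathfrak a_i;x,t).$$
Define $e_j(x,t)$ in the same way with $e$ in place of $m$, and add $t/\sigma_j$. By (1) and (9), only the cell containing $x$ contributes. Hence $m_j\le M_0:=20\alpha\rho_j/\sigma_j$, a constant independent of $j$ and $\Theta$. Put
$$M(x,t)=\sum_{j:\ \sigma_j>\Theta t}m_j(x,t).$$

The number $M(z,2\rho_j)$ is deterministic and involves exactly the indices before $j$. We declare a cell at index $j$ active if it contains a vertex $z$ with $M(z,2\rho_j)\le5M_0$.

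**Lemma 6.1.** *For all $x$ and $t$, we have $M(x,t)\le6M_0$ and $\sum_{j:\sigma_j>\Theta t}e_j(x,t)\le C/\Theta$.*

*Proof.* Let $j$ be the last index that contributes to $M(x,t)$. With positive probability $x$ lies in an active cell, so some $z\in B(x,\rho_j)$ has $M(z,2\rho_j)\le5M_0$. Since $t\le\rho_j$, the monotonicity in (13) shows that the earlier indices contribute at most $5M_0$ to $M(x,t)$. Index $j$ contributes at most $M_0$.

For the errors, the terms $t/\sigma_j$ sum to at most $2/\Theta$. Expand the recursion for the remaining terms. Each annulus that occurs contributes $t/\sigma(x)$ times the product of the coefficients above it.

For $k\ge0$, consider the annuli with $2^k\Theta t<\sigma(x)\le2^{k+1}\Theta t$. The value of $\sigma(x)$ more than halves from one level of the recursion to the next. So these annuli are stopping places in the expansion of $M(x,2^{k+1}t)$, where their coefficients are at least as large. They therefore contribute at most $6M_02^{-k}/\Theta$. Sum over $k$. ∎

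**The upper bound.** Fix a ball $B(x,t)$ with more than one vertex. By (10) and (14), the indices with $\sigma_j>\Theta t$ contribute at most $C\Theta t\,M(x,t)$ to (A). The other indices have total mass $\sum\rho_j\le C\Theta t$. So $\mu_1$ satisfies (A) with constant $C\Theta$.

**The lower bound.** Let $r_j\le d(x,y)\le2r_j$ for one of our indices $j$. We show that $\mu_0+\mu_1$ separates $x$ from $y$ with measure at least a constant times $\rho_j$.

*Case I: $M(x,2\rho_j)>5M_0$ and $M(y,2\rho_j)>5M_0$.* At every earlier index, apply (11) to the cut of the cell containing $x$, if that cell is active. Bound the main terms by (15), noting that $t'=2\rho_j$, and bound the last term by (16). Summing and using Lemma 6.1, we find that $\mu_1$ separates the pair with measure at least
$$c_1r_j\Big(M(x,2\rho_j)+M(y,2\rho_j)-\tfrac32M(x,3r_j)\Big)-\frac{Cr_j}{\Theta}\ \ge\ \Big(c_1M_0-\frac C\Theta\Big)r_j .$$
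We now fix $\Theta$ so large that this is at least $c_1M_0r_j/2$.

*Case II: one of the two weights is at most $5M_0$.* Say $M(y,2\rho_j)\le5M_0$. Then the cell $Q$ of $y$ at index $j$ is always active.

If $B(y,3\rho_j)$ meets every path from $x$ to $o$, then Proposition 3.1 with $b=6\rho_j$ separates $x$ from this ball, and hence from $y$. So assume that some path from $x$ to $o$ avoids the ball.

Next suppose that some $18\sigma_j$-light set $N\subseteq B(y,3\rho_j)$, with $d(y,N)\ge b_j/2$, meets every path from $y$ to $o$. Then $N$ also meets every path from $y$ to $x$. Proposition 3.1 separates $y$ from $N$, and hence from $x$, with measure at least $18\sigma_j$. So assume that there is no such set.

With probability at least $1/2$ we have $B(y,4b_j)\subseteq Q$, and then $d(y,Z_Q)\ge2b_j$. The path from $x$ to $o$ shows that $x\in Z_Q$, so $S_Q(x)=0$. Let $p$ be the winner at $y$. If $\chi(p)=0$, then $d(p,y)\ge b_j$, while (1) gives $d(p,y)\le\rho_j+b_j$. By (8), $N_p$ would then be a set of the kind just excluded. So $S_Q(y)=1$, and $\mu_1$ separates the pair with measure at least $\rho_j/2$.

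Finally, sum the measures $\mu_1$ over the $n$ residue classes and over $r_0\in\{1,2,4,\dots,L/2\}$, and add $\mu_0$. Every distance lies in some interval $[r_j,2r_j]$ for one of these boundedly many choices. After discarding the edge at $o$ and rescaling, we have (A) and (B). This proves Theorem 1.4. ∎
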